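\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\numberwithin{equation}{section}
\newenvironment{Proof}{\par\noindent{\bf Proof.} }{\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\p}{\partial}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Relative Yamabe Invariant in Dimension Three\\ and Flat Handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the boundary conformal classes for which the relative Yamabe
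invariant of a compact oriented $3$-manifold is positive. For a handlebody they
form one component of the complement of a theta locus. This locus consists of
the Riemann surfaces on which the theta characteristic, twisted by some flat
$SU(2)$-bundle over the handlebody, has a holomorphic section. The proof rests on a
uniformization theorem: flat metrics with mean convex boundary are parametrized
by the boundary metric multiplied by the square of the mean curvature. We also
show that the frontier of the positive region consists exactly of the classes which
bound a flat metric with minimal boundary.
\end{abstract}

\section{Introduction}\label{int}

{\bf \ref{int}.1. General setting.} Throughout, $W$ is a compact connected
oriented $3$-manifold with boundary $M\neq\emptyset$. For a metric $\bar g$ on
$W$ we write $g=\bar g|_M$, $R$ for the scalar curvature, and $\nu$ for the
outward unit normal. We write $A$ for the second fundamental form of $M$ and
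$H=\mathrm{tr}\,A$, so that the unit ball has $H=2$. Let $\cC(M)$ be the space
of conformal classes on $M$, with the $C^\infty$-topology. If $\bar C=[\bar g]$
and $C=[g]$, the relative Yamabe constant is
$$
Y_{\bar C}(W,M;C)=\inf_{u>0}
\frac{\int_W(8|du|^2+Ru^2)+2\int_M Hu^2}{\left(\int_W u^6\right)^{1/3}} .
$$
Akutagawa and Botvinnik \cite{AB} defined the {\it relative Yamabe invariant}
$Y(W,M;C)$ as the supremum of these constants over all $\bar C$ which restrict
to $C$. We study the set
$$
\cP(W)=\{C\in\cC(M)\mid Y(W,M;C)>0\}.
$$
A conformal change by a first eigenfunction (see \cite{Escobar}) shows that
$C\in\cP(W)$ is equivalent to each of the following conditions: $C$ is induced by a
metric with $R>0$, $H=0$; by a metric with $R>0$, $H>0$; by a metric with
$R\geq0$, $H>0$.

\head{\ref{int}.2. The positivity problem.} The inequality $Y(W,M;C)>0$ is the
relation on which the gluing and cobordism theory of \cite{AB} is built. Deciding
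when it holds is the conformal form of the fill-in problem for scalar curvature,
see \cite{Gromov,SWW}. If $C$ is not prescribed, the question is topological.
For recent work in higher dimensions see \cite{Chen,Frenck}. In dimension three
the answer is known.

\begin{Theorem}\label{CL}{\rm (Carlotto--Li, \cite{CL1,CL2})}
The manifold $W$ has a metric with $R>0$ and $H>0$ if and only if it is an
interior connected sum $W_1\#\cdots\#W_k\#N$, where the $W_j$ are handlebodies
and $N$ is a closed manifold of positive scalar curvature. In this case the space
of such metrics is contractible; in particular, it is path connected.
\end{Theorem}

This leaves the question of which classes $C$ occur. Constructions give
sufficient conditions. Every handlebody embeds in $\R^3$ with $H>0$ \cite{LM}.
Also $C\in\cP(W)$ if the limit set of the corresponding Schottky group has
Hausdorff dimension less than $1/2$ \cite{SY,Nayatani}. A necessary condition
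comes from the Dirac operator of the boundary, by the work of Hijazi, Montiel and
Zhang \cite{HMZ,HM}. As far as we know, no condition which is both necessary and
sufficient has been found for any handlebody of genus at least two.

For closed simply connected spin manifolds of dimension at least five, the Dirac
operator gives the only obstruction to positive scalar curvature \cite{Stolz}. A
stable version for all fundamental groups is proved in \cite{MWXYZ}. We prove a
statement of this kind for the boundary problem in dimension three. Here the
answer depends on continuous moduli.

\head{\ref{int}.3. The theta locus.} Let $W$ be a handlebody with a spin
structure. A class $C$ turns $M$ into a Riemann surface $M_C$, and the spin
structure gives a square root $K^{1/2}$ of its canonical bundle. We define
$$
\Theta(W)=\left\{C\in\cC(M)\ \left|\
\begin{array}{l}H^0(M_C,K^{1/2}\otimes E)\neq0\ \text{ for some}\\
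\text{flat $SU(2)$-bundle $E$ over $W$}\end{array}\right.\right\}.
$$
For a metric $h$ on $M$, let $\lambda(h)$ be the least absolute value of an
eigenvalue of the Dirac operator of $(M,h)$ twisted by $E$, minimized over the
same bundles $E$. A change of the spin structure of $W$ can be absorbed into $E$,
so $\Theta(W)$ and $\lambda$ do not depend on it. The flat bundles form a
compact family. Hence $\lambda$ is continuous, and $\lambda(h)=0$ exactly when
$[h]\in\Theta(W)$.

\head{Remark.} The locus $\Theta(W)$ is empty in genus $0$ and $1$. In genus
$0$ the degree of $K^{1/2}$ is negative. In genus $1$ the bundle
$K^{1/2}\otimes E$ is a sum of flat unitary line bundles with holonomy $-1$ along
the meridian. In genus at least $3$ the locus is not empty, since there are
curves with a vanishing even theta constant.

\section{Overview of the results}\label{res}

{\bf \ref{res}.1. The positive region.} Our first result shows that positivity
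can be lost only at the theta locus, and describes what happens there.

\begin{Theorem}\label{A}
Let $W$ be a handlebody.
\begin{enumerate}
\item[{\bf (1)}] The set $\cP(W)$ is a connected component of
$\cC(M)\setminus\Theta(W)$. It is the component which contains the class of any
embedding $W\subset\R^3$ with $H>0$.
\item[{\bf (2)}] A class $C$ lies in $\cP(W)$ if and only if it is induced by a
flat metric on $W$ with $H>0$.
\item[{\bf (3)}] A class $C$ lies in the frontier $\p\cP(W)$ if and only if it is
induced by a flat metric on $W$ with $H=0$. In this case $Y(W,M;C)=0$, and the flat
metric attains the invariant.
\end{enumerate}
\end{Theorem}

For example, a connected non-flat closed embedded minimal surface in a flat
$3$-torus splits the torus into two handlebodies \cite{Meeks}. By (3), its
conformal class lies on the frontier of the positive region of each. The general
case reduces to handlebodies.

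\begin{Theorem}\label{B}
For a compact connected oriented $3$-manifold $W$, we have $Y(W,M;C)>0$ if and
only if $W=W_1\#\cdots\#W_k\#N$ as in Theorem \ref{CL} and
$C|_{\p W_j}\in\cP(W_j)$ for all $j$.
\end{Theorem}

\head{\ref{res}.2. Uniformization.} To a metric $\bar g$ with $H>0$ we assign the
metric
$$
h_{\bar g}=(H/2)^2\,g
$$
on $M$. It does not change when $\bar g$ is rescaled. We call two metrics on $W$
{\it equivalent} if they differ by a constant factor and a diffeomorphism which
fixes $M$ pointwise.

\begin{Theorem}\label{U}
Let $W$ be a handlebody, and $h$ any metric on $M$ with $[h]\in\cP(W)$. Then
there is a flat metric $\bar g$ on $W$ with $H>0$ and
$h_{\bar g}=\lambda(h)^2h$. It is unique up to equivalence.
\end{Theorem}

Thus $\bar g\mapsto h_{\bar g}$ identifies the equivalence classes of flat
metrics with $H>0$ with the metrics $h$ such that $[h]\in\cP(W)$ and
$\lambda(h)=1$. We have not found the statement in the literature even for the
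ball. There it is a mean convex counterpart of the Weyl embedding theorem, with no
curvature assumption on $h$.

\begin{Corollary}\label{S}
Let $h$ be any metric on $S^2$, and $\lambda_1$ the first positive eigenvalue of
its Dirac operator. There is an immersion of the closed $3$-ball into $\R^3$ with
$H>0$ and $H^2g=4\lambda_1^2h$. The eigenvalue $\lambda_1$ has complex
multiplicity two, and its nonzero eigenspinors have no zeros.
\end{Corollary}

\head{\ref{res}.3. Fill-ins.} We also obtain the exact amount of mean
curvature which a conformal class can carry.

\begin{Theorem}\label{F}
Let $W$ be a handlebody and $h$ a metric on $M$. There is a metric $\bar g$ on
$W$ with $R\geq0$, $H>0$ and $h_{\bar g}=h$ if and only if $[h]\in\cP(W)$ and
$\lambda(h)\geq1$. If $\lambda(h)=1$, every such metric is flat. If
$\lambda(h)>1$, one can choose it with $R>0$.
\end{Theorem}

The inequality $\lambda(h)\geq 1$ and its equality case are due to Hijazi and
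Montiel \cite{HM} in the untwisted setting. What is new is that the bound is
attained for every $h$.

\head{\ref{res}.4. The method.} An eigenspinor describes a conformal, possibly
branched, surface in $\R^3$ with prescribed $H^2g$, see
\cite{KS,KPP,Friedrich,Taimanov}. The related problem of prescribing $[g]$ and $H$
was studied by Anderson \cite{Anderson}, who obtained branched immersions. We
need to solve a period problem, to exclude branch points, and to fill in the
surface. Minimizing the eigenvalue over flat bundles solves the period problem.
The other two points are handled by a continuity method. Its main step is to show
that a branch point cannot form on the boundary of a mean convex flat manifold.

Section \ref{spin} collects the facts on spinors. Sections \ref{def} and
\ref{comp} prove the deformation and compactness theorems. We deduce the above
results in Section \ref{main}, and list what remains open in Section \ref{open}.

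\section{Spinors and flat metrics}\label{spin}

{\bf \ref{spin}.1. Setting.} Unless stated otherwise, $W$ is a handlebody of
genus $\gamma$ with a fixed spin structure. We identify $SU(2)$ with the unit
quaternions and $\R^3$ with $\mathrm{Im}\,\HH$. Choose disjoint meridian discs
$\Delta_1,\ldots,\Delta_\gamma$ which cut $W$ into a ball, and disjoint product
neighborhoods $N_j=\Delta_j\times[-1,1]$. Let $\eta_j$ be the pull-back to $N_j$ of
a $1$-form of integral one supported in $(-1,1)$. Every flat $SU(2)$-connection on
$W$ is gauge equivalent to an element of the compact set
$$
\Xi=\Big\{\alpha=\sum_j\xi_j\eta_j\ \Big|\ \xi_j\in\mathrm{Im}\,\HH,\ |\xi_j|\leq\pi\Big\}.
$$

The spinor bundle of $(W,\bar g)$ is a right $\HH$-line bundle with an
$\HH$-valued Hermitian product $(\cdot,\cdot)$, whose real part we denote by
$\la\cdot,\cdot\ra$. Clifford multiplication satisfies $e_1\cdot e_2=e_3$ for
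positive orthonormal frames. For a flat connection $\alpha$ we put
$\nabla^\alpha\Psi=\nabla\Psi-\Psi\alpha$, and let $\bar D_\alpha$ be the
corresponding Dirac operator. The complexification of this real bundle with
connection is the usual twisted spinor bundle. Along $M$ we have
\begin{equation}\label{gauss}
\sum_{j=1}^2\nu\cdot e_j\cdot\nabla^\alpha_{e_j}=D_{g,\alpha}-\frac H2 ,
\end{equation}
where $D_{g,\alpha}$ is the intrinsic twisted Dirac operator of $(M,g)$. It is
self-adjoint and anticommutes with $\nu$, so its spectrum is symmetric. Its kernel
is isomorphic to $H^0(M_{[g]},K^{1/2}\otimes E)$. The Lichnerowicz formula reads
\begin{equation}\label{lich}
\int_W\Big(|\nabla^\alpha\Psi|^2+\frac R4|\Psi|^2-|\bar D_\alpha\Psi|^2\Big)
=\int_M\Big(\la D_{g,\alpha}\Psi,\Psi\ra-\frac H2|\Psi|^2\Big).
\end{equation}
We identify the spinor bundles of different metrics in the usual way. If
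$g=e^{2w}h$, then
\begin{equation}\label{conf}
D_{g,\alpha}(e^{-w/2}\varphi)=e^{-3w/2}D_{h,\alpha}\varphi .
\end{equation}

\head{\ref{spin}.2. The eigenvalue estimate.} The following is the argument of
\cite{HM} with a flat twist. It applies to any compact connected spin
$3$-manifold with boundary.

\begin{Proposition}\label{HM}
Let $\bar g$ have $R\geq0$ and $H>0$, and let $h=h_{\bar g}$. Let $\alpha$ be flat,
and $D_{h,\alpha}\varphi=\mu\varphi$ with $\varphi\neq0$, $\mu\geq0$. Then
$\mu\geq1$. If $\mu=1$, then $(H/2)^{1/2}\varphi$ extends to a
$\nabla^\alpha$-parallel spinor on $W$.
\end{Proposition}
\begin{Proof}
Put $\psi=(H/2)^{1/2}\varphi$. By (\ref{conf}), $D_{g,\alpha}\psi=\mu(H/2)\psi$.
We complexify, and denote by subscripts $\pm$ the projections
$\frac12(1\pm i\nu\cdot)$. Then $D_{g,\alpha}\psi_+=\mu(H/2)\psi_-$, and
$|\psi_+|=|\psi_-|$ since $\psi$ is real.

The boundary problem $\bar D_\alpha\Psi=0$, $\Psi_+=\psi_+$ is elliptic, and it has
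a unique smooth solution \cite{HMZ}. Indeed, by Green's formula, a solution of the
homogeneous problem or of its adjoint vanishes on $M$, and hence on $W$. Now
(\ref{lich}) gives
\begin{align*}
\int_W\Big(|\nabla^\alpha\Psi|^2+\frac R4|\Psi|^2\Big)
&=\int_M\frac H2\left(2\mu\,\mathrm{Re}\la\psi_-,\Psi_-\ra-|\psi_+|^2-|\Psi_-|^2\right)\\
&=\int_M\frac H2\left((\mu^2-1)|\psi_+|^2-|\Psi_--\mu\psi_-|^2\right).
\end{align*}
Thus $\mu\geq1$. If $\mu=1$, then $\Psi$ is parallel and $\Psi|_M=\psi$, and we
take the real part of $\Psi$.
\end{Proof}

In particular, $\cP(W)\cap\Theta(W)=\emptyset$ for a handlebody.

\head{\ref{spin}.3. The spinor representation.} We recall the classical
description of surfaces by spinors \cite{Friedrich,KS,Taimanov}. For a spinor
$\varphi$ on $(M,h)$ we define the $\R^3$-valued $1$-form
$$
\theta_\varphi(X)=(\varphi,X\cdot\varphi),\qquad\text{so that}\quad
|\theta_\varphi|^2=|\varphi|^4h .
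$$
Let $D_{h,\alpha}\varphi=\mu\varphi$. In a local gauge with $\alpha=0$ we have
$d\theta_\varphi(e_1,e_2)=2\,\mathrm{Im}(\varphi,D\varphi)=0$. Hence $\theta_\varphi$
is closed for the flat differential $d_\alpha=d+[\alpha\wedge\cdot\,]$. Where
$\varphi\neq0$, a local primitive $f$ is a conformal immersion into $\R^3$, with
\begin{equation}\label{data}
\text{induced metric }\ |\varphi|^4h\qquad\text{and mean curvature }\ 2\mu|\varphi|^{-2}.
\end{equation}
In an isothermal coordinate $z$ with $h=e^{2w}|dz|^2$, the spinor
$e^{w/2}\varphi$ becomes a map $\Phi=(u,v)$ to $\C^2$ such that
\begin{equation}\label{sys}
\p_{\bar z}u=U\bar v,\qquad \p_{\bar z}v=-U\bar u,\qquad U=\mu e^w/2 .
\end{equation}
Up to a rigid motion of $\R^3=\C\times\R$,
\begin{equation}\label{weier}
df=\left(u^2dz-\bar v^2d\bar z,\ -2\,\mathrm{Re}(uv\,dz)\right),
\qquad |df|^2=|\Phi|^4|dz|^2 .
\end{equation}

Now let $\bar g$ be flat. Its spinor bundle is flat, so for some $\alpha\in\Xi$
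there is a $\nabla^\alpha$-parallel spinor $\Psi$ with $|\Psi|=1$. By
(\ref{gauss}), $D_{g,\alpha}\Psi=(H/2)\Psi$ on $M$. The form
$\bar\theta(X)=(\Psi,X\cdot\Psi)$ is a $d_\alpha$-closed coframe with
$|\bar\theta|^2=\bar g$. Its primitive on the universal cover $\hat W$ is a
developing map $\dev:\hat W\to\R^3$. Conversely, any $d_\alpha$-closed coframe
defines a flat metric.

We say that $\bar g$ {\it realizes} $h$ if $\bar g$ is flat, $H>0$, and
$h_{\bar g}=t^2h$ for a constant $t>0$. In this case write $g=e^{2w}h$, and put
$\varphi=e^{w/2}\Psi|_M$. Then
\begin{equation}\label{real}
D_{h,\alpha}\varphi=t\varphi,\qquad g=|\varphi|^4h,\qquad
\bar\theta|_M=\theta_\varphi,\qquad t=\lambda(h).
\end{equation}
The last equality follows from the first one and Proposition \ref{HM}.

\section{Deformation Theorem}\label{def}

{\bf \ref{def}.1. The periods.} Let $\theta$ be a $d_\alpha$-closed $\R^3$-valued
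form on $M$. Its {\it meridian periods} are the integrals
$\int_{\p\Delta_j}\theta$, taken in a gauge over $N_j$ in which $\alpha=0$.

\begin{Lemma}\label{per}
Let $\lambda(h)>0$, and let $D_{h,\alpha}\varphi=\lambda(h)\varphi$ for some
$\alpha\in\Xi$. Then the meridian periods of $\theta_\varphi$ vanish.
\end{Lemma}
\begin{Proof}
Let $\zeta$ be a $d_\alpha$-parallel $\R^3$-valued function on $N_j$. The
connection $\alpha+t\zeta\eta_j$ is flat for all $t$. Its Dirac operator is
$D_{h,\alpha}+tB$, where
$$
B\varphi=-\sum_k\nu\cdot e_k\cdot\varphi\,\zeta\,\eta_j(e_k).
$$
By Rellich's theorem, the eigenvalue $\lambda(h)$ splits into analytic branches.
Their derivatives at $t=0$ are the eigenvalues of the quadratic form
$\int_M\la B\varphi,\varphi\ra$ on the eigenspace. By the definition of
$\lambda(h)$, every branch has a minimum at $t=0$. So this form vanishes. Since
$\nu\cdot e_1=e_2$ and $\nu\cdot e_2=-e_1$, we obtain
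$$
0=\int_M\la B\varphi,\varphi\ra=\int_M\eta_j\wedge\la\zeta,\theta_\varphi\ra
=\pm\Big\la\zeta,\int_{\p\Delta_j}\theta_\varphi\Big\ra .
$$
This holds for every $\zeta$.
\end{Proof}

The next lemma is an elementary case of the Ehresmann--Thurston principle.

\begin{Lemma}\label{ext}
Let $\alpha_i\to\alpha$ in $\Xi$, and let $\bar\theta$ be $d_\alpha$-closed on $W$.
Let $\theta_i$ be $d_{\alpha_i}$-closed forms on $M$ with zero meridian periods,
such that $\theta_i\to\bar\theta|_M$ smoothly. Then $\theta_i=\bar\theta_i|_M$ for
$d_{\alpha_i}$-closed forms $\bar\theta_i$ on $W$ with $\bar\theta_i\to\bar\theta$
smoothly.
\end{Lemma}
\begin{Proof}
Cut $W$ along the discs $\Delta_j$. On the resulting ball $\bar\theta$ has a
$d_\alpha$-primitive. The cut surface $M$ is a sphere with $2\gamma$ holes. On it
$\alpha_i$ has trivial holonomy and $\theta_i$ has no periods, so $\theta_i$ has a
$d_{\alpha_i}$-primitive. We normalize all primitives to vanish at one point of
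$M$. Then they converge on the cut surface.

The jumps of the primitives across the cuts are parallel, so they extend to
parallel functions on $N_j$. Removing the jumps with a fixed cut-off, we obtain
$$
\bar\theta=d_\alpha F+\sum_j\tau_j\eta_j,\qquad
\theta_i=d_{\alpha_i}f_i+\sum_j\tau_{ij}\eta_j .
$$
Here $F$ is smooth on $W$, $f_i$ is smooth on $M$, and $f_i\to F|_M$. The functions
$\tau_{ij}$ are $d_{\alpha_i}$-parallel on $N_j$, and $\tau_{ij}\to\tau_j$. Extend
$f_i$ to functions $F_i\to F$ on $W$, and put
$\bar\theta_i=d_{\alpha_i}F_i+\sum_j\tau_{ij}\eta_j$.
\end{Proof}

\head{\ref{def}.2. Openness.} The rigidity statement of Proposition \ref{HM}
takes the place of the implicit function theorem.

\begin{Theorem}\label{openness}
Let $\bar g$ realize $h$, and let $h_i\to h$. Then, along a subsequence, $h_i$ is
realized by metrics $\bar g_i$ which converge smoothly to $\bar g$. In
particular, the set of realized metrics is open.
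\end{Theorem}
\begin{Proof}
Choose $\alpha_i\in\Xi$ and $\varphi_i$ with
$D_{h_i,\alpha_i}\varphi_i=\lambda(h_i)\varphi_i$ and $\|\varphi_i\|_{L^2}=1$. By
elliptic estimates, along a subsequence $\alpha_i\to\alpha$ and
$\varphi_i\to\varphi\neq0$ smoothly, with $D_{h,\alpha}\varphi=\lambda(h)\varphi$.

Write $g=e^{2w}h$. Since $h_{\bar g}=\lambda(h)^2h$, Proposition \ref{HM} gives
$\varphi=e^{w/2}\Psi|_M$ for a $\nabla^\alpha$-parallel spinor $\Psi$ of $\bar g$.
Multiplying all $\varphi_i$ by one constant, we may assume that $|\Psi|=1$. Then
$\bar\theta(X)=(\Psi,X\cdot\Psi)$ is a $d_\alpha$-closed coframe of $\bar g$, and
$\theta_{\varphi_i}\to\bar\theta|_M$.

By Lemmas \ref{per} and \ref{ext}, the forms $\theta_{\varphi_i}$ extend to
$d_{\alpha_i}$-closed forms $\bar\theta_i\to\bar\theta$. For large $i$ these are
coframes, so $\bar g_i=|\bar\theta_i|^2$ is a flat metric, and $\bar g_i\to\bar g$.
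In particular, its mean curvature is positive. By (\ref{data}),
$h_{\bar g_i}=\lambda(h_i)^2h_i$.
\end{Proof}

\section{Compactness Theorem}\label{comp}

{\bf \ref{comp}.1. Setting.} We allow the limit eigenvalue to be zero.

\begin{Theorem}\label{compact}
Let $\bar g_i$ realize $h_i$, and let $h_i\to h$. After passing to a subsequence
and to equivalent metrics, $\bar g_i$ converges smoothly to a flat metric $\bar g$
on $W$ with
$$
[g]=[h],\qquad H\geq0,\qquad (H/2)^2g=\lambda(h)^2h .
$$
\end{Theorem}

We start with a version of Frankel's argument \cite{Frankel}.

\begin{Lemma}\label{collar}
Let $\bar g$ be flat with $H>0$, and let the principal curvatures of $M$ be at
most $b$ in absolute value. Then the normal exponential map embeds
$M\times[0,1/b)$ into $W$.
\end{Lemma}
\begin{Proof}
Suppose that the normal injectivity radius $r$ is less than $1/b$. There are no
focal points within distance $r$. By Klingenberg's argument, there is a geodesic
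of length $2r$, orthogonal to $M$ at its ends $x,y$, which is locally shortest
among curves with ends on $M$. The sum of the second variations along two parallel
orthonormal normal fields equals $-H(x)-H(y)<0$. This is a contradiction.
\end{Proof}

We also use the following observation. The Gauss curvature $K$ of the surface
(\ref{weier}) satisfies $\Delta\log|\Phi|^2=-K|\Phi|^4$. Hence the Harnack
inequality gives:
\begin{enumerate}
\item[$(*)$] if nowhere vanishing maps $\Phi_i$ converge locally uniformly on a
connected domain, and the curvatures $K_i$ are uniformly bounded, then the limit
vanishes either everywhere or nowhere.
\end{enumerate}

\head{\ref{comp}.2. Proof of Theorem \ref{compact}.} Let $\alpha_i$ and
$\varphi_i$ be as in (\ref{real}). We rescale $\bar g_i$ so that
$\|\varphi_i\|_{L^2}=1$. Along a subsequence $\alpha_i\to\alpha$, and $\varphi_i$
converges smoothly to an eigenspinor $\varphi\neq0$ with eigenvalue $\lambda(h)$.
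By unique continuation, $\varphi$ does not vanish on any open set.

Let $b_i$ be the largest absolute value of a principal curvature of $M$ for
$\bar g_i$, attained at a point $x_i$. In Steps 1--3 we assume that $b_i\to\infty$
and derive a contradiction. Step 4 completes the proof. We pass to subsequences
without further mention.

\head{Step 1. The blow-up.} The second fundamental forms converge where
$\varphi\neq0$. Hence $x_i\to p$ with $\varphi(p)=0$. Choose convergent isothermal
coordinates for the metrics $h_i$ near $p$. Let $\Phi_i$ be the corresponding
solutions of (\ref{sys}); their potentials $U_i$ converge smoothly.

We may write (\ref{sys}) as $\p_{\bar z}\Phi_i=B_i\Phi_i$ with uniformly bounded
matrix functions $B_i$. On a small fixed disc, the Cauchy transform and the
contraction principle give matrix solutions $G_i$ of $\p_{\bar z}G_i=B_iG_i$
which are uniformly close to the identity in $C^{1/2}$. Then $\Phi_i=G_iF_i$ with
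$F_i$ holomorphic (the similarity principle). We may assume that $G_i$ converges
uniformly and that $F_i\to F\not\equiv0$. After a constant linear change, neither
component of $F$ vanishes identically. By Hurwitz's theorem, near $p$ each
component of $F_i$ is a polynomial of fixed degree times a function whose limit
does not vanish at $p$.

Let $r_i$ be the least radius such that
$\max_{|z-x_i|\leq r_i}|\Phi_i|=2|\Phi_i(x_i)|$. Then $r_i\to0$. Put
$$
\hat\Phi_i(z)=\Phi_i(x_i+r_iz)/|\Phi_i(x_i)| .
$$
By the above factorization, $\hat\Phi_i$ is the product of a matrix function which
tends to an invertible constant and a polynomial map of bounded degree. Since
$\hat\Phi_i$ is bounded on the unit disc, it converges locally uniformly to a
polynomial map $P=(u,v):\C\to\C^2$. We have $|P(0)|=1$ and
$\max_{|z|\leq1}|P|=2$, so $P$ is not constant. The convergence is smooth, because
$\hat\Phi_i$ solves (\ref{sys}) with potentials tending smoothly to zero.

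In Steps 1--3 we rescale $\bar g_i$ so that the boundary metric is
$|\hat\Phi_i|^4|dz|^2$. Since $P(0)\neq0$, the rescaled curvature at $x_i$ is
bounded. By the choice of $x_i$, all principal curvatures of $M$ are now bounded
by a constant $b$. By $(*)$, the map $P$ has no zeros. Therefore $u/v$ is not
constant, and (\ref{weier}) defines a non-flat minimal immersion $f:\C\to\R^3$.

After a rotation, $\ell=\deg u>\deg v$, with $\ell\geq1$. By (\ref{weier}), the
horizontal part of $f$ is $C^1$-asymptotic to a nonzero multiple of $z^{2\ell+1}$.
In particular, it is proper, and the unit normal tends to a vertical vector at
infinity.

Let $\hat W_i$ be the universal cover of $(W,\bar g_i)$, with developing map
$\dev_i$. Let $S_i\subset\p\hat W_i$ be a lift of the disc $\{|z|<R_i\}$. We choose
the maps $\dev_i$, and let $R_i\to\infty$ slowly, so that
$\|\dev_i-f\|_{C^2(S_i)}\to0$. Since $f$ is proper, points of the closure of $S_i$
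at bounded distance from $z=0$ in $\hat W_i$ stay in a fixed disc of $\C$.

\head{Step 2. The rest of the boundary recedes.} Let $d_i(x)$ be the distance in
$\hat W_i$ from $x\in S_i$ to $S_i'=\p\hat W_i\setminus S_i$. We claim that
$d_i\to\infty$ locally uniformly on $\C$. The argument is in the spirit of the
half-space theorems for parabolic surfaces, cf.\ \cite{Mazet}.

Suppose the claim is false. The functions $d_i$ are $1$-Lipschitz on the boundary,
so they converge locally uniformly to a finite function $d$ on $\C$. By Lemma
\ref{collar}, a path of length less than $1/b$ with ends on the boundary projects
to a boundary path of length less than $2/b$. Hence $m=\inf d\geq1/b$.

We first describe the shortest paths. Let $\Omega=\{d<m+\epsilon\}$, where
$\epsilon>0$ will depend only on $b$. Let $x$ lie in a fixed compact subset of
$\Omega$, let $i$ be large, and let $\sigma$ be a shortest path from $x$ to $S'_i$.
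It stays away from the rim of $S_i$. Let $x'$ be its last point on $S_i$. From $x'$
on, $\sigma$ is a straight segment, which meets the boundary orthogonally at its
end $y$. If $x'\neq x$, this segment is tangent to $S_i$ at $x'$, since otherwise
$\sigma$ could be shortened there.

Suppose that the segment is tangent to $S_i$ at $x'$. Moving $x'$ along $S_i$ by a
distance $t\leq 1/(2b)$ in the direction of the segment decreases $d_i$ by at least
$t-O(bt^2)$. For suitable $t$ and $\epsilon$ the decrease is at least $2\epsilon$.
This contradicts $d\geq m$. Thus $\sigma$ is a segment from $x$ to $y$ through the
interior, and it is transverse to the boundary at both ends.

It follows that $d_i(x_1)\leq|\dev_i x_1-\dev_i y_1|$ for all boundary points
$x_1$ near $x$ and $y_1$ near $y$. Let $c\in(0,1]$ be the cosine of the angle
between $\sigma$ and the inward normal at $x$. Let $\beta$ be a smooth function which
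touches $d_i$ from below at $x$. Then
$|\dev_i x_1-\dev_i y_1|^2-\beta(x_1)^2$ has a local minimum at $(x,y)$. We
differentiate it along boundary geodesics with initial vectors $X$ at $x$ and $Z$
at $y$. This gives $|\nabla\beta|^2=1-c^2$ and
\begin{equation}\label{two}
\tfrac12\nabla^2(\beta^2)(X,X)\leq|X-Z|^2-\beta c\,A_x(X,X)-\beta A_y(Z,Z).
\end{equation}
Let $L$ be the rotation through the angle $\arccos c$ which takes the tangent
plane at $x$ to the tangent plane at $y$. Put $Z=LX$ in (\ref{two}), and sum over an
orthonormal basis. Since $H>0$, we get $\frac12\Delta(\beta^2)\leq2(1-c)$. Hence
$$
\Delta\log\beta=\frac{\frac12\Delta(\beta^2)-2|\nabla\beta|^2}{\beta^2}
\leq-\frac{2c(1-c)}{\beta^2}\leq0 .
$$
So $\log d_i$ is superharmonic near any compact subset of $\Omega$, for large $i$.
The coordinate $z$ is conformal for every $i$, and therefore $\log d$ is
superharmonic on $\Omega$. Then $\min\{\log d,\log(m+\epsilon)\}$ is a bounded
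superharmonic function on $\C$. It must be constant, so $d\equiv m$.

Now choose a point $z_0$ at which $f$ has principal curvatures $\pm\kappa\neq0$.
Since $d_i\to m$, there are functions
$\beta_i=\mathrm{const}-\epsilon_i|z-z_0|^2$, with $\epsilon_i\to0$, which touch $d_i$
from below at points tending to $z_0$. At these points $c\to1$, and the left-hand
side of (\ref{two}) tends to zero. Let $e_\pm$ be the unit principal directions
there. We apply (\ref{two}) to $X=(1\pm m\kappa)e_\pm$ and $Z=Le_\pm$, add the two
inequalities, and use $H(y)>0$. In the limit we obtain
$$
0\leq2m^2\kappa^2-m\kappa\left((1+m\kappa)^2-(1-m\kappa)^2\right)=-2m^2\kappa^2 .
$$
This contradiction proves the claim.

\head{Step 3. The end cannot be filled in.} We arrange that the limit of the
inward normals along the end of $f$ points upwards. Fix a large horizontal disc $Q$
centered at the origin. For large $i$, the points of $S_i$ which lie over the
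circle $\p Q$ form one closed curve $\Gamma_i$. It covers $\p Q$ exactly $2\ell+1$
times, and along it the upward direction points strictly into $\hat W_i$. Fix $T$
greater than the heights of all points of the discs $S_i$ lying over $Q$, for
large $i$.

From each point of $\Gamma_i$ we move vertically upwards in $\hat W_i$. The ray
reaches the height $T$ without meeting the boundary again. Indeed, it cannot meet
$S_i'$ by Step 2. A first return to $S_i$ would occur on $\Gamma_i$, where an
upward ray enters $\hat W_i$ and cannot leave it. The endpoints of the rays form a
loop $\Gamma_i'$, which $\dev_i$ maps to $\p Q\times\{T\}$.

No point of $S_i$ develops into $Q\times\{T\}$. So, by Step 2, all segments in
$Q\times\{T\}$ which start at the image of a fixed point of $\Gamma'_i$ lift to the
interior of $\hat W_i$. These lifts define a continuous section of $\dev_i$ over
$Q\times\{T\}$. By uniqueness of lifts, $\Gamma_i'$ lies in this section.

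Since $2\ell+1>1$, there are two distinct points of $\Gamma_i$ over the same point
of $\p Q$. We have shown that their rays have the same endpoint. But the
starting point of a ray is the first boundary point reached by moving down from its
endpoint. So the two points coincide, which is a contradiction.

\head{Step 4. Convergence.} We return to the normalization
$\|\varphi_i\|_{L^2}=1$. We now know that the numbers $b_i$ are bounded by some
$b$. By $(*)$, the spinor $\varphi$ has no zeros. Hence the metrics $g_i$ and the
second fundamental forms $A_i$ converge smoothly. By Lemma \ref{collar}, the
collars $M\times[0,1/(2b)]$ are embedded. Their metrics
$dr^2+g_i((1-rA_i)\,\cdot\,,(1-rA_i)\,\cdot\,)$ converge smoothly.

Next, the distance to the boundary is uniformly bounded. Otherwise arbitrarily
large Euclidean balls in $\hat W_i$ touch the boundary from inside. Near a limit of
the contact points, the limit surface then lies on the outer side of its tangent
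plane. Since $H\geq0$, it is planar there by the strong maximum principle. By
(\ref{data}), $\lambda(h)=0$. So the limit surface is minimal, and hence totally
geodesic everywhere. This forces $\gamma=1$, which is impossible, since
$\Theta(W)=\emptyset$ in genus one.

Thus the diameters are bounded above and the volumes below. Extend the collar
metrics outwards by a convergent sequence of metrics which end as products, and
take the doubles. These closed manifolds have uniform bounds on the curvature and
all its derivatives. By the Cheeger--Gromov compactness theorem, they converge
smoothly modulo diffeomorphisms. The collar embeddings converge as well, so after a
small isotopy the diffeomorphisms respect them. Restricting to $W$, we obtain
diffeomorphisms which fix $M$ pointwise and make $\bar g_i$ converge to a flat
metric. Its boundary data are given by (\ref{data}) with $\mu=\lambda(h)$. This
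proves Theorem \ref{compact}. \hfill$\Box$

\section{Proofs of the main theorems}\label{main}

{\bf \ref{main}.1. Proof of Theorem \ref{A}.} Choose an embedding
$W\subset\R^3$ with $H>0$, see \cite{LM}. It realizes a metric $h_0$. Let $\cal D$
be the component of $\cC(M)\setminus\Theta(W)$ which contains $[h_0]$. The set
$\tilde{\cal D}=\{h\mid[h]\in{\cal D}\}$ is connected, and $\lambda>0$ on it. By
Theorems \ref{openness} and \ref{compact}, the realized metrics form an open and
closed subset of $\tilde{\cal D}$. So every $h\in\tilde{\cal D}$ is realized.

A flat metric with $H>0$ induces a class in $\cP(W)$. Hence ${\cal D}\subset\cP(W)$.
On the other hand, $\cP(W)$ is connected by Theorem \ref{CL}, and it misses
$\Theta(W)$ by Proposition \ref{HM}. Therefore $\cP(W)={\cal D}$. This proves (1)
and (2), and also the existence part of Theorem \ref{U}.

Let $C=[h]\in\p\cP(W)$. By (1), $C\in\Theta(W)$, so $\lambda(h)=0$. Theorem
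\ref{compact} gives a flat metric with $H=0$ which induces $C$. Its relative Yamabe
constant is zero. Since $C\notin\cP(W)$, we get $Y(W,M;C)=0$.

Conversely, let $\bar g$ be flat with $H=0$. By (\ref{gauss}), its parallel spinor
restricts to a harmonic spinor, so $[g]\in\Theta(W)$. In particular
$\gamma\geq2$, and $A\not\equiv0$. Hence there is a function $\chi>0$ on $M$ with
$\Delta\chi+|A|^2\chi>0$, namely a first eigenfunction of the Jacobi operator.
Moving the boundary inwards by the distance $t\chi$ gives flat metrics with
$H=t(\Delta\chi+|A|^2\chi)+O(t^2)>0$. Their boundary classes tend to $[g]$ as
$t\to0$. So $[g]\in\p\cP(W)$. \hfill$\Box$

\head{\ref{main}.2. Proof of Theorem \ref{U}.} It remains to prove uniqueness.
There are two steps.

\head{Step 1.} Let $\bar g$ and $\bar g'$ realize $h$. Let $\alpha'$ and
$\varphi'$ be associated with $\bar g'$ as in (\ref{real}). By Proposition
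\ref{HM}, $\varphi'$ also comes from a $\nabla^{\alpha'}$-parallel spinor of
$\bar g$. We rescale $\bar g$ so that this spinor has unit length. Then the two
metrics have $d_{\alpha'}$-closed coframes with the same restriction
$\theta_{\varphi'}$ to $M$. Since $\p\hat W$ is connected, we can choose developing
maps which agree on $\p\hat W$. They have the same holonomy. They also have the same
inward normal, because it is the direction of the mean curvature vector.

\head{Step 2.} Let ${\cal U}\subset\tilde{\cal D}$ be the set of metrics all of
whose realizations are equivalent. First, $h_0\in{\cal U}$. Indeed, by Step 1,
any realization of $h_0$ is induced, up to scale, by an immersion $W\to\R^3$ which
restricts to the given embedding of $M$. By degree, this immersion is a
diffeomorphism onto the enclosed region.

The set $\cal U$ is closed in $\tilde{\cal D}$. Let $h_i\in{\cal U}$ tend to $h$,
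and let $\bar g$, $\bar g'$ realize $h$. By Theorem \ref{openness}, along a
subsequence both are limits of realizations of $h_i$. The equivalences between these
realizations subconverge to an equivalence between $\bar g$ and $\bar g'$.

The set $\cal U$ is open. Let $h_i\to h\in{\cal U}$, and let $\bar g_i$,
$\bar g_i'$ realize $h_i$. By Theorem \ref{compact}, we may assume that both
sequences converge to the same metric. Choose developing maps $\dev_i$, $\dev_i'$ as
in Step 1, normalized at a base point. They converge to the same developing map. So
for large $i$ there is a unique equivariant map $F_i:\hat W\to\hat W$ close to the
identity with $\dev_i'\circ F_i=\dev_i$. It fixes the boundary, and descends to an
equivalence between $\bar g_i$ and $\bar g'_i$.

Since $\tilde{\cal D}$ is connected, ${\cal U}=\tilde{\cal D}$. \hfill$\Box$

\head{\ref{main}.3. Proofs of Corollary \ref{S} and Theorem \ref{F}.} For the
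ball, $\Theta(W)=\emptyset$ and $\lambda(h)=\lambda_1$. Hence every $h$ is
realized, and the developing map is the required immersion. By Proposition \ref{HM},
every eigenspinor with eigenvalue $\lambda_1$ comes from a parallel spinor on the
ball. The parallel spinors form a quaternionic line, and the nonzero ones have no
zeros. This proves Corollary \ref{S}.

The conditions of Theorem \ref{F} are necessary by Proposition \ref{HM}. If
$\lambda(h)=1$, that proposition gives a nonzero $\nabla^\alpha$-parallel spinor,
and hence a locally parallel coframe. So $\bar g$ is flat. Conversely, let
$[h]\in\cP(W)$, let $\lambda=\lambda(h)\geq1$, and let $\bar g$ realize $h$. If
$\lambda=1$, we are done. If $\lambda>1$, the problem
$$
-\Delta u=1\ \text{ on }W,\qquad 4\p_\nu u+(1-\lambda^{-1})Hu=0\ \text{ on }M
$$
has a positive solution. The metric $u^4\bar g$ has scalar curvature $8u^{-5}>0$
and mean curvature $u^{-2}H/\lambda$. Therefore
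$h_{u^4\bar g}=\lambda^{-2}h_{\bar g}=h$. \hfill$\Box$

\head{\ref{main}.4. Proof of Theorem \ref{B}.} The condition is sufficient by the
connected sum construction of Gromov and Lawson \cite{GL}, performed in the
interior.

Conversely, let $C$ be induced by a metric with $R>0$ and $H>0$. By Theorem
\ref{CL}, $W=W_1\#\cdots\#W_k\#N$, and this metric is joined to a connected sum
metric through metrics with $R>0$ and $H>0$. We give $W$ the connected sum spin
structure. Every flat $SU(2)$-connection on $W_j$, gauged to vanish near the
connected sum ball, extends over $W$. A harmonic spinor on $\p W_j$ extends by zero
to $M$. So by Proposition \ref{HM}, the conformal class of $\p W_j$ avoids
$\Theta(W_j)$ along the whole path. At the connected sum metric this class lies in
$\cP(W_j)$. By Theorem \ref{A}(1), it stays there. \hfill$\Box$

\section{Notes on the remaining classes}\label{open}

{\bf \ref{open}.1. The negative case.} For a handlebody, Theorem \ref{A} gives
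$Y(W,M;C)\leq0$ outside the closure of $\cP(W)$. We have not proved that the
inequality is strict there, and we do not compute the nonzero values of the
invariant.

\begin{Problem}
Is every class outside the closure of $\cP(W)$ induced by a hyperbolic metric on
$W$ with minimal boundary? Does this metric attain $Y(W,M;C)$?
\end{Problem}

\head{\ref{open}.2. Other components.} Theorem \ref{A} singles out one component
of $\cC(M)\setminus\Theta(W)$. We do not know whether there are others. The proof
of Proposition \ref{HM} applies to flat unitary bundles of any rank, which suggests
the following question.

\begin{Problem}
Suppose that $H^0(M_C,K^{1/2}\otimes E)=0$ for all flat unitary bundles $E$ over
the handlebody $W$. Does it follow that $Y(W,M;C)>0$?
\end{Problem}

\end{document}
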